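# Instance-Optimal Mean Estimation in High Dimensions: Beyond the Trace and Beyond Moment Assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The optimal error for estimating a mean in $\mathbb R^d$ is known in the worst case over particular classes of distributions, such as those with bounded covariance or bounded $1+\alpha$ moments. Dang, Lee, Song and Valiant determined the error distribution by distribution when $d=1$, and asked for the same in higher dimensions.

We answer this question for every distribution $p$ with a finite mean, in every dimension, up to absolute constants. We define an explicit error function $\epsilon_{n,\delta}(p)$ and give a polynomial-time estimator that attains it knowing only $\delta$. We also show that no estimator does better on small perturbations of $p$ whose tails are no heavier than those of $p$. The error function tends to the sub-Gaussian rate as $n\to\infty$. At finite $n$ it can be polynomially smaller, even for bounded distributions, because nearly orthogonal samples can be discarded however many there are.

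As a consequence, one estimator is minimax optimal, simultaneously, over every class defined by rotation-invariant convex moment conditions. We also show that the density-ratio neighborhoods used in one dimension cannot serve as the benchmark: every estimator misses their local minimax error by a factor $\Omega(d^{1/4})$ on some distribution.

## 1 Introduction

Given $n$ i.i.d. samples from an unknown distribution $p$ on $\mathbb R^d$, how accurately can its mean be estimated, in Euclidean norm and with probability $1-\delta$? When $p$ has covariance $\Sigma$, Lugosi and Mendelson [LM19a] attained error of order
$$\sqrt{\frac{\operatorname{tr}\Sigma+\|\Sigma\|\log\frac1\delta}{n}},\tag{1}$$
and Hopkins [Hop20] did so in polynomial time. This *sub-Gaussian rate* is optimal for Gaussians. When the one-dimensional marginals have only $1+\alpha$ moments, Cherapanamjeri, Tripuraneni, Bartlett and Jordan [CTBJ22] found the optimal rate, with an estimator that is given $\alpha$. Both results describe the hardest member of a class. Neither says how hard a given distribution is.

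For $d=1$, Dang, Lee, Song and Valiant [DLSV23] settled this finer question. They showed that the error on $p$ is governed by $p$ with its most extreme $O(\log\frac1\delta/n)$ mass trimmed. For $\mathbb R^d$, they conjectured that (1) cannot be beaten asymptotically near any distribution. They also posed the problem of finding an error function, with matching upper and lower bounds, that covers distributions without a covariance.

We solve this problem. The answer differs from a trimmed version of (1), because high dimensions offer a second way to beat that rate. Samples that point in nearly orthogonal directions contribute much to the trace and little to the mean.

For example, take $d=n$ and constant $\delta$. Let $X$ be uniform on the unit sphere with probability $n^{-1/3}$, equal to $2e_1$ with probability $n^{-2/3}$, and $0$ otherwise. The rate (1) is of order $n^{-2/3}$. Discarding the samples beyond some radius does not help, since one either keeps the noise of the sphere or loses the contribution of the atom. Our estimator has error $O(n^{-5/6})$ on this distribution.

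### 1.1 Our Results and Techniques

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\hat z=z/|z|$, with $\hat 0=0$. For $X\sim p$ we put
$$Z=X-\mu_p,\qquad R=|Z|,\qquad k=\log\tfrac1\delta .$$
Throughout, $\delta\le\frac1{10}$ and $k/n$ is below a sufficiently small absolute constant. The letter $C$ denotes absolute constants, which may change from line to line.

**Definition 1.** For a distribution $p$ with a finite mean and for $\epsilon>0$, let
$$H_p(\epsilon)=\sup_{|u|=1}\ \mathbb E\,\min\left(|\langle Z,u\rangle|+\frac{R}{\sqrt n},\ \ \frac{R^2+k\langle Z,u\rangle^2}{n\epsilon}\right).$$
The *error function* is $\epsilon_{n,\delta}(p)=\inf\{\epsilon>0: H_p(\epsilon)\le\epsilon\}$.

The two arguments of the minimum are the price of discarding a point and the price of keeping it. Always taking the second gives exactly (1), so $\epsilon_{n,\delta}(p)$ never exceeds the sub-Gaussian rate.

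Our estimator may discard $O(k)$ arbitrary samples, together with *any number* of samples whose directions are spread out. It uses this freedom to minimize the empirical version of (1). Below, $K$ is a sufficiently large absolute constant.

> **Algorithm 1.** Inputs: $x_1,\dots,x_n$ and $\delta$.
>
> 1. Among balls that are centered at a sample and contain more than $n/2$ samples, find a smallest one. Let $c$ be its center.
> 2. Repeat $\lceil\log_2 n\rceil$ times. Put $y_i=x_i-c$, and find $w,\alpha,\beta\in[0,1]^n$ minimizing
> $$J(w)=\sum_i w_i|y_i|^2+k\,\Big\|\sum_i w_iy_iy_i^\top\Big\|$$
> subject to
> $$w_i+\alpha_i+\beta_i=1,\qquad \sum_i\alpha_i\hat y_i\hat y_i^\top\preceq KI,\qquad \sum_i\beta_i\le Kk .$$
> Replace $c$ by $c+\frac1n\sum_i w_iy_i$.
> 3. Return $\hat\mu=c$.

Each iteration is a semidefinite program of size polynomial in $n$ and $d$. Any feasible point within a constant factor of the optimum suffices.

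**Theorem 2.** *For every $d$ and every distribution $p$ on $\mathbb R^d$ with a finite mean, with probability at least $1-\delta$, Algorithm 1 satisfies*
$$|\hat\mu-\mu_p|\le C\,\epsilon_{n,\delta}(p).$$
*This remains true if an adversary inspects the samples and replaces up to $10k$ of them.*

The matching lower bound holds even for an estimator that is told $p$, provided the data may come from a small perturbation of $p$. For a random vector $W$ and $t\ge0$, write $W\preccurlyeq tZ$ if
$$\mathbb E f(W)\le\sup_{U\text{ orthogonal}}\mathbb E f(tUZ)\qquad\text{for every convex } f:\mathbb R^d\to\mathbb R .$$
This says that the tails of $W$ are no heavier than those of $tZ$. In particular, it bounds every moment of order at least 1 of the norm and of the worst marginal.

**Theorem 3.** *There is an absolute constant $C_0$ such that the following holds. For every $p$ with a finite mean and every $\gamma\in(0,1]$, there is a finite family of distributions $q$ such that, with $Y\sim q$:*

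1. *$X$ and $Y$ can be coupled so that $|Y-X|\le\gamma(R+\mathbb ER)$ almost surely;*
2. *$Y-\mu_q\preccurlyeq(1+\gamma)Z$;*
3. *$|\mu_q-\mu_p|\le\gamma\,\epsilon_{n,\delta}(p)$;*
4. *$\epsilon_{n,\delta}(q)\le C_0\,\epsilon_{n,\delta}(p)$.*

*For every estimator there is a $q$ in the family on which, given $n$ samples, its error is at least $\frac{\gamma}{200}\epsilon_{n,\delta}(p)$ with probability greater than $\delta$.*

Together, the two theorems show that Algorithm 1 is neighborhood optimal in the sense of [DLSV23], for the neighborhoods given by properties 1–4 (Section 4.1). They also have a consequence that does not mention neighborhoods. Call $\mathcal C$ a *moment class* if
$$\mathcal C=\{p:\ \mathbb Ef(X-\mu_p)\le1\ \text{ for all } f\in\mathcal F\},$$
where $\mathcal F$ is a family of convex functions closed under composition with orthogonal maps. Examples are bounds on Schatten norms of the covariance, on moments or Orlicz norms of the marginals or of the norm, and any combination of these.

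**Corollary 4.** *For every nonempty moment class $\mathcal C$, the minimax error at confidence $1-\delta$ equals $\sup_{p\in\mathcal C}\epsilon_{n,\delta}(p)$ up to absolute constants. Algorithm 1 attains it for all such classes simultaneously.*

This recovers the rates of [LM19a] and [CTBJ22] with a single estimator, and it gives new ones. For instance, suppose $d\ge n$ and $\sigma\le m\le\sigma\sqrt n$. Over the class with $\|\Sigma\|\le\sigma^2$ and $\mathbb E|X-\mu_p|\le m$, the minimax error is of order
$$\frac{\sqrt{\sigma m}}{n^{1/4}}+\sigma\sqrt{\frac{k}{n}},\tag{2}$$
whereas (1) guarantees only $\sigma\sqrt{d/n}$. The calculations are in Appendix A.

Combined with Theorem 3, the next proposition proves a version of the asymptotic conjecture of [DLSV23].

**Proposition 5.** *If $p$ is fixed, has covariance $\Sigma\neq0$, and $k/n\to0$, then the ratio of $\epsilon_{n,\delta}(p)$ to (1) tends to 1.*

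Our hard instances move points slightly, whereas those of [DLSV23] reweight them, with $\mathrm dq/\mathrm dp\le2$. In finite samples, some change of this kind is necessary.

**Proposition 6.** *Let $\delta=\frac1{10}$ and $n\ge\sqrt d$. For every estimator there is a distribution $p$ on $\mathbb R^d$ on which its error is at least $d^{3/4}/(13n)$ with probability greater than $\delta$. Yet an estimator that knows $p$ has error at most $4\sqrt d/n$, with probability at least $1-\delta$, on every $q$ with $\mathrm dq/\mathrm dp\le2$.*

**Techniques.** Most of the work is in Theorem 2. Definition 1 chooses which points to discard separately for each direction $u$, while an estimator must make one choice for all directions. A factorization argument produces such a choice (Section 2.1). It also shows that, apart from $O(k/n)$ mass, the discarded points have spread-out directions.

The main difficulty is to pass this property to the sample. Matrix concentration would lose a logarithm. Retaining a constant fraction of the spread-out points is not enough either, because their total squared length may be arbitrarily large compared with the target. We process them from most to least spread out against a moving matrix barrier, and show that a point that is spread out by a factor $\kappa$ is rejected with probability $O(1/\kappa)$ (Sections 2.2 and 2.3). A deterministic argument then shows that each iteration of the algorithm halves the error, up to an additive $O(\epsilon_{n,\delta}(p))$ (Section 2.4).

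### 1.2 Open Questions

**Other norms.** Our proofs rely on Euclidean geometry. For $\ell_p$ norms with $p>2$, even the worst-case rates behave differently [ACHLZ26]. What replaces Definition 1 for a general norm?

**Running time and constants.** We have optimized neither. Can $O(\epsilon_{n,\delta}(p))$ be attained in nearly linear time?

**Smaller neighborhoods.** Which neighborhoods smaller than ours still admit a single estimator that is optimal at every distribution?

### 1.3 Related Work

The closest work is [DLSV23], whose question and notion of optimality we use. Lee, McKelvie, Song and Valiant [LMSV25] showed that, on the line, sub-Gaussian estimators that tolerate outliers are neighborhood optimal. Instance-optimal location estimation on the line under shape constraints is studied in [CV25, WG26]. Van Parys and Zwart [vPZ26] find exact error exponents for a known one-dimensional moment class.

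In high dimensions, the rate (1) is attained efficiently in [Hop20, CFB19, DKP20], among others. Infinite variance is treated in [CTBJ22] under moments of the marginals and in [WCMR24] under moments of the norm. Moment adaptation for reweighting estimators is studied in [ORT26]. The distribution-dependent bound of [LM19b] holds in any norm, but it contains the expected error of the sample mean, which is of order $n^{-2/3}$ in our opening example.

Several of our tools are adapted from earlier work.

- Minimizing a weighted covariance after deleting a few points, and iterating on the center, come from robust statistics [DKKLMS16, SCV18, CDG19]. The constraint on $\alpha$ is the new element of Algorithm 1. Its first step is standard and appears in [CTBJ22].
- Lemma 7 is a form of the factorization theorems of Grothendieck, Nikishin and Maurey; see [Pis12].
- The barrier method is due to Batson, Spielman and Srivastava [BSS12], with random versions in [SV13, CMP16]. In particular, a matrix barrier whose inverse decreases in expectation is used in [CMP16].
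- The clipping step in Proposition 11 follows [LM21], and the lower bound uses the methods of Le Cam and Assouad [Tsy09].

## 2 Proof of the Upper Bound

The function $H_p(\epsilon)$ is nonincreasing and $\epsilon H_p(\epsilon)$ is nondecreasing, so $H_p$ is continuous. Unless $p$ is a point mass, $\epsilon_{n,\delta}(p)$ is therefore positive and is the unique solution of $H_p(\epsilon)=\epsilon$. For a point mass, Theorem 3 is trivial, and the argument of this section works with every $\epsilon>0$.

In Sections 2 and 3 we set
$$\epsilon=\epsilon_{n,\delta}(p),\qquad\Lambda=n\epsilon,\qquad \Phi(z,y)=\min\Big(\sqrt y,\ \frac{|z|^2+ky}{\Lambda}\Big).$$
Definition 1 gives
$$\sup_{|u|=1}\mathbb E\,\Phi(Z,\langle Z,u\rangle^2)\le\epsilon\qquad\text{and}\qquad \mathbb ER\le2\sqrt n\,\epsilon.\tag{3}$$
For the second bound, note that $T=R/(\sqrt n\epsilon)$ satisfies $\mathbb E\min(T,T^2)\le1$ and $T\le1+\min(T,T^2)$.

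### 2.1 Decomposing the distribution

**Lemma 7.** *Let $W$ be an integrable random vector. Let $F(z,y)$ be measurable in $z$, concave and nondecreasing in $y\ge0$, with $0\le F(z,y)\le\sqrt y$. Suppose that $\mathbb EF(W,\langle W,u\rangle^2)\le\eta$ for all unit $u$. Then:*

*(a) $\mathbb EF(W,W^\top MW)\le4\eta$ for every $M\succeq0$ of trace 1.*

*(b) For some such $M$, $\mathbb E[F'(W,W^\top MW)\langle W,u\rangle^2]\le4\eta$ for all unit $u$. Here $F'$ is the right derivative in $y$, and $\infty\cdot0=0$.*

**Proof.** Concavity and monotonicity give
$$\min(1,t)F(z,y)\le F(z,ty)\le\max(1,t)F(z,y).$$
Let $g\sim\mathcal N(0,M)$ be independent of $W$. For fixed $z$, the variable $\langle z,g\rangle^2$ is distributed as $(z^\top Mz)N^2$ with $N$ standard normal, and $\mathbb E\min(1,N^2)\ge\frac12$. Hence
$$\tfrac12\,\mathbb EF(W,W^\top MW)\le\mathbb EF(W,\langle W,g\rangle^2)\le\eta\,\mathbb E\max(1,|g|^2)\le2\eta,$$
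which is (a).

For (b), let $M$ maximize $\mathbb EF(W,W^\top MW)$. A maximizer exists by compactness and dominated convergence. Put $y=W^\top MW$. Comparing $M$ with $(M+suu^\top)/(1+s)$ for $s>0$ gives
$$\mathbb EF(W,y+s\langle W,u\rangle^2)\le(1+s)\,\mathbb EF\Big(W,\frac{y+s\langle W,u\rangle^2}{1+s}\Big)\le(1+s)\,\mathbb EF(W,y).$$
Subtract $\mathbb EF(W,y)$, divide by $s$, and let $s\downarrow0$. Fatou's lemma and (a) give (b). ∎

We use this to split space into a good part, a spread-out part, and outliers. We write $\mathbb E[\,\cdot\,;A]$ for expectation restricted to $Z\in A$.

**Lemma 8.** *There are a partition $\mathbb R^d=G_0\cup B_0\cup O_0$, with $0\in G_0$, and a function $\kappa:B_0\to(\frac12,\infty)$ such that:*

- *$n\mathbb E[R^2;G_0]\le4\Lambda^2$, $\ n\mathbb E[ZZ^\top;G_0]\preceq(8\Lambda^2/k)I$, and $n|\mathbb E[Z;G_0]|\le6\Lambda$;*
- *$n\mathbb E[\kappa(Z)\hat Z\hat Z^\top;B_0]\preceq8I$ and $n\mathbb E[R^2/\kappa(Z);B_0]\le4\Lambda^2$;*
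- *$n\Pr(Z\in O_0)\le8k$.*

**Proof.** By (3), Lemma 7 applies to $Z$ and $\Phi$ with $\eta=\epsilon$. Take $M$ from part (b), and put
$$\varphi(z)=\sqrt{z^\top Mz},\qquad G_0=\{z:\ |z|^2+k\varphi(z)^2\le\Lambda\varphi(z)\}.$$
We evaluate $\Phi$ and $\Phi'$ at $(z,\varphi(z)^2)$.

On $G_0\setminus\{0\}$ we have $\Phi\ge|z|^2/\Lambda$ and $0<\varphi\le\Lambda/k$. Thus $\Phi'\ge\min(\frac1{2\varphi},\frac k\Lambda)\ge\frac k{2\Lambda}$. Parts (a) and (b) give the first two bounds for $G_0$.

Outside $G_0$ we have $\Phi=\varphi$ and $\Phi'=1/(2\varphi)$. By (b), $\varphi>0$ almost surely there, and
$$n\mathbb E[\varphi;G_0^c]\le4\Lambda,\qquad n\mathbb E[ZZ^\top/\varphi;G_0^c]\preceq8\Lambda I.\tag{4}$$
Since $\mathbb E[Z;G_0]=-\mathbb E[Z;G_0^c]$, Cauchy–Schwarz and (4) give $n|\mathbb E[Z;G_0]|\le\sqrt{32}\,\Lambda$.

Let $B_0=\{z\notin G_0:\ 0<\varphi(z)\le\Lambda/(2k)\}$, and let $O_0$ be the rest of $G_0^c$. Markov's inequality and (4) give the bound for $O_0$. On $B_0$ we have $|z|^2>\Lambda\varphi-k\varphi^2\ge\Lambda\varphi/2$. So $\kappa(z)=|z|^2/(\Lambda\varphi(z))$ exceeds $\frac12$, and the two bounds for $B_0$ follow from (4). ∎

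### 2.2 Selecting samples with a moving barrier

**Lemma 9.** *Let $v_1,\dots,v_N$ be independent square-integrable random vectors, let $D_t=\sum_{s\le t}\mathbb Ev_sv_s^\top$, and let $b>0$. There is a rule that accepts or rejects each $t$ on the basis of $v_1,\dots,v_t$, such that*
$$\sum_{t\text{ accepted}}v_tv_t^\top\preceq bI+2D_N$$
*always holds. For fixed $v$, the probability over $v_1,\dots,v_{t-1}$ that $t$ is rejected when $v_t=v$ is:*

*(a) at most $2|v|^2/b$;*

*(b) at most $8\|D_{t-1}\|/b^2$, if $|v|=1$ and $b\ge4$.*

**Proof.** Put $A_0=bI$ and $S_t=\mathbb Ev_tv_t^\top$. At step $t$, let $\bar A=A_{t-1}+2S_t$. If $v_t^\top\bar A^{-1}v_t\le\frac12$, accept and set $A_t=\bar A-v_tv_t^\top$. Otherwise reject and set $A_t=\bar A$. Every $A_t$ is positive definite, and $A_N\succ0$ is the first claim.

By the Sherman–Morrison formula, in either case
$$A_t^{-1}\preceq\bar A^{-1}+2\bar A^{-1}v_tv_t^\top\bar A^{-1}.$$
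The matrix $Q=2\bar A^{-1/2}S_t\bar A^{-1/2}$ satisfies $0\preceq Q\prec I$, so $I+Q\preceq(I-Q)^{-1}$. Therefore
$$\mathbb E[A_t^{-1}\mid v_1,\dots,v_{t-1}]\preceq\bar A^{-1}+2\bar A^{-1}S_t\bar A^{-1}\preceq(\bar A-2S_t)^{-1}=A_{t-1}^{-1}.$$
Thus $\mathbb EA_t^{-1}\preceq I/b$ for all $t$.

Rejection of $v$ implies that $\ell=v^\top A_{t-1}^{-1}v$ exceeds $\frac12$. Since $\mathbb E\ell\le|v|^2/b$, Markov's inequality gives (a).

For (b), the bound $A_{t-1}\preceq(b+2\|D_{t-1}\|)I$ gives
$$\ell\ge\ell_0:=\frac1b-\frac{2\|D_{t-1}\|}{b^2}.$$
So $\ell-\ell_0$ is nonnegative, has mean at most $2\|D_{t-1}\|/b^2$, and exceeds $\frac14$ upon rejection. Apply Markov's inequality to it. ∎

### 2.3 Decomposing the sample

Call a tuple $(z_1,\dots,z_n)$ *$L$-regular* if $[n]$ has a partition $G\cup B\cup V\cup O$ such that:

1. $G=\{i\notin O: z_i\in G_0\}$, and $\sum_G|z_i|^2+k\|\sum_Gz_iz_i^\top\|\le L\Lambda^2$;
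2. $\|\sum_B\hat z_i\hat z_i^\top\|\le L$ and $\sum_B|z_i|\le L\sqrt n\,\Lambda$;
3. $\sum_V|\langle z_i,u\rangle|\le L\Lambda$ for every unit $u$;
4. $|O|\le Lk$.

Let $Z_1,\dots,Z_n$ be the centered samples, before any corruption.

**Lemma 10.** *For an absolute constant $L_0$, the tuple $(Z_1,\dots,Z_n)$ is $L_0$-regular with probability at least $\frac12$.*

**Proof.** Let $I_G,I_B,I_O$ be the sets of indices of the samples in $G_0,B_0,O_0$.

*The good samples.* Apply Lemma 9(a) to $v_i=Z_i\mathbf 1[Z_i\in G_0]$ with $b=\Lambda^2/k$. Let $G$ be the set of accepted indices in $I_G$, and put $O=I_O\cup(I_G\setminus G)$. By Lemma 8,
$$\Big\|\sum_GZ_iZ_i^\top\Big\|\le\frac{17\Lambda^2}{k},\qquad\mathbb E\sum_G|Z_i|^2\le4\Lambda^2,\qquad\mathbb E|O|\le16k .$$

*The spread-out samples.* For $j\ge0$, let $B^j=\{z\in B_0:2^{j-1}<\kappa(z)\le2^j\}$ and $s_j=\|\mathbb E[\hat Z\hat Z^\top\mid Z\in B^j]\|$, with $s_j=0$ for null sets. Lemma 8 gives
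$$n\Pr(Z\in B^j)\,s_j\le16\cdot2^{-j}.\tag{5}$$
For $i\in I_B$, let $j(i)$ be the level with $Z_i\in B^{j(i)}$. Then $\Delta=\sum_{i\in I_B}s_{j(i)}$ has mean at most 32.

Condition on the set $I_B$ and on the levels $j(i)$. The samples remain independent. Order $I_B$ by decreasing level, breaking ties by index, and apply Lemma 9 to the unit vectors $\hat Z_i$. Do this once for each $b\in\{4,8,16,\dots\}$, and call the accepted set $T_b$. Then
$$\Big\|\sum_{T_b}\hat Z_i\hat Z_i^\top\Big\|\le b+2\Delta.\tag{6}$$

By Lemma 9(b), the conditional probability that $i$ is rejected, given also $Z_i$, is at most $8b^{-2}\sum s_{j(i')}$. Here the sum runs over $i'\in I_B\setminus\{i\}$ with $j(i')\ge j(i)$. We now average over the other samples, which are independent of $Z_i$. By (5), on the event $Z_i\in B_0$,
$$\Pr(i\notin T_b\mid Z_i)\le\frac8{b^2}\cdot32\cdot2^{-j(i)}\le\frac{256}{b^2\kappa(Z_i)}.$$
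Hence, by Lemma 8, the rejected squared length $r_b=\sum_{I_B\setminus T_b}|Z_i|^2$ satisfies
$$\mathbb Er_b\le\frac{1024\Lambda^2}{b^2}.$$

Put $B=T_4$ and $V=I_B\setminus T_4$. Almost surely $r_b\to0$, so each $i\in V$ lies in $T_{2b}\setminus T_b$ for some $b$. By Cauchy–Schwarz and (6), for every unit $u$,
$$\sum_V|\langle Z_i,u\rangle|\le\sum_b\sqrt{(2b+2\Delta)\,r_b}\le\sqrt{2+2\Delta}\;\Gamma,\qquad\text{where }\ \Gamma=\sum_b\sqrt{b\,r_b}.$$
Moreover, $\mathbb E\Gamma\le32\Lambda\sum_bb^{-1/2}\le60\Lambda$.

Finally, $\mathbb E\sum_i|Z_i|\le2\sqrt n\,\Lambda$ by (3). By Markov's inequality, with probability at least $\frac12$ each of $\sum_G|Z_i|^2$, $|O|$, $\Delta$, $\Gamma$ and $\sum_i|Z_i|$ is at most ten times the stated bound on its mean. Regularity follows. ∎

To reach probability $1-\delta$ we use two standard inequalities.

**Fact 1** ([Tal95, Theorem 3.1.1]). *Let $\mathcal A\subseteq\Omega^n$ have probability at least $\frac12$ under a product measure, and draw $x$ from that measure. With probability at least $1-4\cdot2^{-t}$, there are $y,y'\in\mathcal A$ such that $x_i\in\{y_i,y_i'\}$ for all but at most $t$ indices.*

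**Fact 2** (Talagrand's inequality, in the form of [Bou02]). *Consider a countable class of functions with $|f|\le\lambda$ and $n\mathbb Ef(Z)^2\le v$. With probability at least $1-e^{-t}$, the supremum $S=\sup_f|\sum_i(f(Z_i)-\mathbb Ef(Z))|$ is at most $C(\mathbb ES+\sqrt{vt}+\lambda t)$.*

**Proposition 11.** *There is an absolute constant $L\ge1$ for which the following holds with probability at least $1-\delta$. For every tuple $(z_1,\dots,z_n)$ that differs from $(Z_1,\dots,Z_n)$ in at most $10k$ places, there is a partition $[n]=G\cup B\cup O$ with $|O|\le Lk$ and*
$$\sum_G|z_i|^2+k\Big\|\sum_Gz_iz_i^\top\Big\|\le L\Lambda^2,\qquad\Big|\sum_Gz_i\Big|\le L\Lambda,\tag{7}$$
$$\Big\|\sum_B\hat z_i\hat z_i^\top\Big\|\le L,\qquad\sum_B|z_i|\le L\sqrt n\,\Lambda.\tag{8}$$

**Proof.** *Regularity.* Apply Fact 1 to the set of $L_0$-regular tuples, with $t=6k$. The failure probability is $4\cdot2^{-6k}\le\delta/2$. Otherwise, apart from at most $16k$ indices that include the corrupted ones, $z_i$ agrees with one of two $L_0$-regular tuples. Give each such index the part it has in a tuple that it agrees with, and put the exceptional indices in $O$.

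The quantities in the definition of regularity are subadditive, and they can only decrease when indices are removed. So $(z_i)$ is $L_1$-regular with $L_1=2L_0+16$, and $z_i=Z_i$ for $i\notin O$.

*The sum over $G$.* Let $\psi$ clip a real number to $[-\lambda,\lambda]$, where $\lambda=\Lambda/k$. Then $|t-\psi(t)|\le t^2/\lambda$. For unit $u$, put $f_u(z)=\psi(\langle z,u\rangle)\mathbf 1[z\in G_0]$. Lemma 8 gives
$$n\mathbb Ef_u^2\le8\Lambda^2/k,\qquad n|\mathbb Ef_u|\le6\Lambda+8\Lambda .$$
By symmetrization and contraction [LT91, Lemma 6.3 and Theorem 4.12], the supremum $S$ for this class has $\mathbb ES\le4\sqrt{n\mathbb E[R^2;G_0]}\le8\Lambda$.

Apply Fact 2 with $t=2k$ to a countable dense set of directions. Except with probability $\delta/2$, we get $|\sum_if_u(Z_i)|\le C\Lambda$ for all unit $u$. On this event,
$$\Big|\sum_G\langle z_i,u\rangle\Big|\le C\Lambda+\lambda|O|+\frac1\lambda\sum_G\langle z_i,u\rangle^2\le C\Lambda .$$

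*Absorbing $V$.* Condition 3 shows that every signed sum of any of the $z_i$ with $i\in V$ has norm at most $L_1\Lambda$. Averaging over random signs gives $\sum_V|z_i|^2\le L_1^2\Lambda^2$.

If $V$ is nonempty, apply Lemma 7 to the uniform distribution on $(z_i)_{i\in V}$, with $F=\sqrt y$. This yields $\varphi_i\ge0$, vanishing only when $z_i=0$, such that
$$\sum_V\varphi_i\le4L_1\Lambda,\qquad\sum_{i\in V,\ \varphi_i>0}z_iz_i^\top/\varphi_i\preceq8L_1\Lambda I .$$
At most $4L_1k$ indices have $\varphi_i>\Lambda/k$; move these to $O$. The others satisfy $\sum z_iz_i^\top\preceq(8L_1\Lambda^2/k)I$; move these to $G$. Now (7) and (8) hold with an absolute constant $L$. ∎

### 2.4 Bounding the error of the estimator

The rest of the proof is deterministic. We work on the event of Proposition 11, with $z_i=x_i-\mu_p$, and we take $K=10L$ in Algorithm 1. We first show that feasible weights of small cost give nearly the same estimate.

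**Lemma 12.** *If $(w,\alpha,\beta)$ and $(w',\alpha',\beta')$ are feasible for the same center $c$, then*
$$\Big|\sum_i(w_i-w_i')y_i\Big|\le\sqrt{2KJ(w)}+\sqrt{2KJ(w')}.$$

**Proof.** We have $(w_i-w_i')_+\le\min(w_i,\alpha_i'+\beta_i')\le\sqrt{w_i\alpha_i'}+\sqrt{w_i\beta_i'}$. For a unit vector $u$, Cauchy–Schwarz bounds $\sum_i(w_i-w_i')_+|\langle y_i,u\rangle|$ by
$$\sqrt{\sum_i\alpha_i'\langle\hat y_i,u\rangle^2}\sqrt{\sum_iw_i|y_i|^2}+\sqrt{\sum_i\beta_i'}\sqrt{\sum_iw_i\langle y_i,u\rangle^2}\le\sqrt{2KJ(w)} .$$
The negative parts are bounded in the same way. ∎

**Lemma 13.** *For any center $c$, let $c'$ be the next center, and let $D=\max(|c-\mu_p|,\epsilon)$. Then*
$$|c'-\mu_p|\le C\big(\epsilon^{2/3}D^{1/3}+D\sqrt{k/n}\big).$$

**Proof.** We exhibit feasible weights with small cost and small error. Put
$$A=n\epsilon^{2/3}D^{1/3}\ge\Lambda,\qquad\tau=(4L)^{1/3}\sqrt n\,\epsilon^{1/3}D^{2/3}.$$
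Split $B$ into $B_1=\{i\in B:|z_i|\ge\tau\}$ and $B_2=B\setminus B_1$. Let $I=G\cup B_2$, and take $w^*=\mathbf 1_I$, $\alpha^*=\mathbf 1_{B_1}$ and $\beta^*=\mathbf 1_O$.

*Feasibility.* By (8), $|B_1|\le L\sqrt n\,\Lambda/\tau$. Hence
$$|B_1|\,D^2/\tau^2\le\tfrac14\qquad\text{and}\qquad|B_1|\,D\le CA .$$
If $B_1$ is nonempty, then $\tau\ge2D$, so $|y_i|\ge|z_i|/2$ on $B_1$. For unit $u$ this gives
$$\sum_{B_1}\langle\hat y_i,u\rangle^2\le8\sum_{B_1}\frac{\langle z_i,u\rangle^2+D^2}{|z_i|^2}\le8L+2\le K .$$
Also $|O|\le Kk$, so the weights are feasible.

*Cost.* By (8),
$$\sum_{B_2}|z_i|^2\le\tau L\sqrt n\,\Lambda\le CA^2,\qquad\Big\|\sum_{B_2}z_iz_i^\top\Big\|\le L\tau^2\le CnD^2 .$$
Combining this with (7) and $|y_i-z_i|\le D$ gives $J(w^*)\le C(A^2+nkD^2)$. The minimizer $w$ satisfies the same bound.

*Error.* Cauchy–Schwarz and (8) give $|\sum_{B_2}z_i|\le\sqrt{L\sum_{B_2}|z_i|^2}\le CA$. With (7), this yields $|\sum_Iz_i|\le CA$. Now write
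$$n(c'-\mu_p)=\sum_i(w_i-w_i^*)y_i+\sum_Iz_i+(|B_1|+|O|)(c-\mu_p).$$
By Lemma 12 and the bounds above, each of the three terms has norm at most $C(A+\sqrt{nk}\,D)$. ∎

**Proof of Theorem 2.** By (7) and (8), $\sum_{G\cup B}|z_i|\le2L\sqrt n\,\Lambda$. Since $|O|<n/4$, more than $n/2$ samples lie within $r=8L\sqrt n\,\epsilon$ of $\mu_p$. The ball chosen in Step 1 therefore has radius at most $2r$ and contains one of these samples. So the initial center is within $3r$ of $\mu_p$.

Since $k/n$ is small, Lemma 13 and the AM–GM inequality give
$$|c'-\mu_p|\le\tfrac12|c-\mu_p|+C\epsilon .$$
After $\lceil\log_2n\rceil$ iterations, the error is at most $3r/n+2C\epsilon=O(\epsilon)$. ∎

## 3 Proof of the Lower Bound

By compactness, the supremum in $H_p(\epsilon)=\epsilon$ is attained at some unit vector $u$. Put
$$a=|\langle Z,u\rangle|,\qquad m=\mathbb ER,\qquad s_1=\min(a,ka^2/\Lambda),\qquad s_2=\min(a,R^2/\Lambda).$$
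Then $\epsilon\le\mathbb Es_1+\mathbb Es_2+m/\sqrt n$, so one of these three terms is at least $\epsilon/3$. By (3), we also have $\mathbb Es_1\le\epsilon$, $\mathbb Es_2\le\epsilon$ and $m/\sqrt n\le2\epsilon$. The construction adds slightly biased noise to $X$, in a way that depends on which term is large.

**Definition 14.** Choose an integer $\ell$ and functions $\rho,h$ of $X$ as follows, with $0/0=0$.

- **Case 1:** $\mathbb Es_1\ge\epsilon/3$. Take $\ell=1$, $\rho=a$ and $h=s_1/(4a)$.
- **Case 2:** $\mathbb Es_2\ge\epsilon/3$. Take $\ell=d$, $\rho=R$ and $h=s_2/(4R)$.
- **Case 3:** $m/\sqrt n\ge\epsilon/3$. Take $\ell=d$, $\rho=m$ and $h=1/(4\sqrt n)$.

Fix $\theta\in\{\pm1\}^\ell$. Given $X$, let $\zeta_1,\dots,\zeta_\ell$ be independent signs with means $\theta_jh$. We view $\mathbb R^\ell$ as the first $\ell$ coordinates of $\mathbb R^d$. Let $q_\theta$ be the law of
$$Y=X+\frac\gamma5\,\xi,\qquad\text{where }\ \xi=\frac{\rho\,\zeta}{\sqrt\ell}.$$

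In each case $0\le h\le\frac14$, and
$$\mathbb E\xi=\mathbb E[\rho h]\,\frac{\theta}{\sqrt\ell},\qquad\frac\epsilon{12}\le\mathbb E[\rho h]\le\frac\epsilon2.\tag{9}$$
Properties 1 and 3 of Theorem 3 follow from (9) and $|\xi|=\rho\le R+m$. The next three subsections prove the remaining claims.

### 3.1 Lower bounding the error

**Lemma 15.** *Let $X$ be any random element and $h=h(X)\in[0,1]$. Given $X$, let $\zeta_1,\dots,\zeta_\ell$ be independent signs with means $\theta_jh$. Suppose that either $\ell=1$ and $\mathbb Eh^2\le\frac k{16n}$, or $\mathbb Eh^2\le\frac1{16n}$. Fix $b>0$. Then every estimator of $b\theta/\sqrt\ell$ from $n$ copies of $(X,\zeta)$ has, for some $\theta$, error at least $b/\sqrt{10}$ with probability greater than $\delta$.*

**Proof.** If $\theta$ and $\theta'$ differ in one coordinate, the two laws of $(X,\zeta)$ have Hellinger affinity $\mathbb E\sqrt{1-h^2}\ge1-\mathbb Eh^2$. By Le Cam's inequality [Tsy09, Lemma 2.3], the two error probabilities of any test between them sum to at least $\frac12(1-\mathbb Eh^2)^{2n}$.

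Guess $\theta$ from the signs of the estimate. If a fraction $\omega$ of the signs is wrong, then the error is at least $b\sqrt\omega$.

In the first case, the sum of error probabilities is at least $\frac12e^{-k/4}$. This exceeds $2\delta$ because $\delta\le\frac1{10}$. In the second case, the sum is at least $\frac7{16}$. So $\mathbb E\omega\ge\frac7{32}$ for uniformly random $\theta$, and $\Pr(\omega\ge\frac1{10})\ge\frac7{32}-\frac1{10}>\delta$. ∎

In Case 1 we have $h^2\le ks_1/(16\Lambda)$, so $\mathbb Eh^2\le k/(16n)$. In Case 2 we have $h^2\le s_2/(16\Lambda)$, so $\mathbb Eh^2\le1/(16n)$. In Case 3 we have $h^2=1/(16n)$.

Since $Y$ is a function of $(X,\zeta)$, Lemma 15 applies to the estimation of $\mu_{q_\theta}-\mu_p$. By (9), every estimator has error at least
$$\frac\gamma5\cdot\frac\epsilon{12}\cdot\frac1{\sqrt{10}}\ge\frac{\gamma\epsilon}{200}$$
with probability greater than $\delta$ on some $q_\theta$.

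### 3.2 Checking that $Y-\mu_q\preccurlyeq(1+\gamma)Z$

For convex $f$, the function $t\mapsto\sup_U\mathbb Ef(tUZ)$ is even and convex, and hence nondecreasing for $t\ge0$. By convexity, $W_1\preccurlyeq t_1Z$ and $W_2\preccurlyeq t_2Z$ imply $W_1+W_2\preccurlyeq(t_1+t_2)Z$, whatever the dependence between $W_1$ and $W_2$. It therefore suffices to show that $\xi-\mathbb E\xi\preccurlyeq5Z$. We use two observations.

*Drift.* Let $W$ be a real random variable with $|W|\le a$, and let $v$ be a unit vector. With an independent uniform sign $\varsigma$, symmetrization and convexity give
$$\mathbb Ef((W-\mathbb EW)v)\le\mathbb Ef(2\varsigma Wv)\le\mathbb Ef(2\varsigma\langle Z,u\rangle v).$$
For each value of $\varsigma$, choose orthogonal maps $U_1,U_2$ that send $u$ to $\varsigma v$ and satisfy $U_2=-U_1$ on $u^\perp$. Then $\varsigma\langle Z,u\rangle v=\frac12(U_1Z+U_2Z)$. Hence $(W-\mathbb EW)v\preccurlyeq2Z$.

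*Noise.* Consider Cases 2 and 3. Given $X$, the coordinates of $\xi-\mathbb E[\xi\mid X]$ are independent, centered, and bounded by $2\rho/\sqrt d$. Replacing them by $\pm2\rho/\sqrt d$, with independent uniform signs, can only increase $\mathbb Ef$.

We may take these signs to be those of an independent uniform unit vector $S$. Then $\mathbb E[S\mid\operatorname{sign}S]=\mathbb E|S_1|\cdot\operatorname{sign}S$, and $\sqrt d\,\mathbb E|S_1|\ge\sqrt{2/\pi}$. By Jensen's inequality,
$$\mathbb Ef(\xi-\mathbb E[\xi\mid X])\le\mathbb Ef(t\rho S)\le\mathbb Ef(tRS),\qquad t=\frac{2}{\sqrt d\,\mathbb E|S_1|}\le3 .$$
Since $RS$ has the law of $UZ$ for a Haar-distributed $U$, we get $\xi-\mathbb E[\xi\mid X]\preccurlyeq3Z$.

In Case 1, the drift bound applies to $\xi$ itself. In Case 2, it applies to $\mathbb E[\xi\mid X]=\frac14s_2\theta/\sqrt d$, and we add the noise bound. In Case 3, $\mathbb E[\xi\mid X]$ is constant and the noise bound suffices. This proves property 2.

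### 3.3 Showing that $\epsilon_{n,\delta}(q)\le C_0\,\epsilon_{n,\delta}(p)$

Let $Z'=Y-\mu_q$. By (3) and (9), $|Z'|\le2R+\sqrt n\,\epsilon$. Thus $\mathbb E|Z'|/\sqrt n\le5\epsilon$ and $|Z'|^2/\Lambda\le8R^2/\Lambda+2\epsilon$.

Given $X$, the vector $\xi$ has a mean of norm $\rho h$ and covariance at most $(\rho^2/\ell)I$. So in all three cases, for each unit $v$,
$$y_v:=\mathbb E[\langle Z',v\rangle^2\mid X]\le C\big(\langle Z,v\rangle^2+a^2+\epsilon^2+R^2/d+m^2/d\big).$$
Concavity of $\Phi$ in its second argument gives
$$H_q(\epsilon)\le7\epsilon+8\sup_{|v|=1}\mathbb E\,\Phi(Z,y_v).$$

Since $\Phi(Z,\cdot)$ is subadditive, we can treat the five terms of $y_v$ separately. The first three contribute at most $\epsilon$ each, by (3) and $\Phi(z,y)\le\sqrt y$. The fourth contributes at most $4\epsilon$, by Lemma 7(a) with $M=I/d$.

For the fifth, put $g(t)=\min(t,kt^2/\Lambda)$. Considering $R\ge m$ and $R<m$ separately gives
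$$\Phi(Z,m^2/d)\le\Phi(Z,R^2/d)+m^2/\Lambda+g(m/\sqrt d).$$
Here $m^2/\Lambda\le4\epsilon$ by (3). A convex Huber function lies between $g/2$ and $g$ on $[0,\infty)$, so Jensen's inequality gives
$$g(m/\sqrt d)\le2\,\mathbb Eg(R/\sqrt d)\le2\,\mathbb E\Phi(Z,R^2/d)\le8\epsilon .$$

Altogether, $H_q(\epsilon)\le C_0\epsilon$ for an absolute constant $C_0\ge1$. As $H_q$ is nonincreasing, $H_q(C_0\epsilon)\le C_0\epsilon$. This is property 4, and it completes the proof of Theorem 3. ∎

## 4 Neighborhood Optimality in High Dimensions

### 4.1 Algorithm 1 is neighborhood optimal

Let $N^\gamma_{n,\delta}(p)$ be the set of distributions with properties 1–4 of Theorem 3. Theorem 2 and property 4 show that Algorithm 1 has error $O(\epsilon_{n,\delta}(p))$ throughout this neighborhood. Theorem 3 shows that no estimator, even one designed for $p$, has error below $\frac\gamma{200}\epsilon_{n,\delta}(p)$ throughout it. For fixed $\gamma$, the local minimax error at every $p$ is therefore $\Theta(\epsilon_{n,\delta}(p))$.

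In [DLSV23], an error function $\epsilon'$ is a *neighborhood Pareto bound* if, for every $p$, no estimator attains $\epsilon'(q)$ on all neighbors $q$ of $p$ while strictly beating $\epsilon'(p)$ on $p$. An estimator is *neighborhood optimal* if it attains a constant multiple of such a bound. By property 4 and Theorem 3, the function $\frac{\gamma}{400C_0}\epsilon_{n,\delta}$ is a neighborhood Pareto bound for $N^\gamma_{n,\delta}$. So Algorithm 1 is neighborhood optimal, with loss $O(1/\gamma)$ in error and no loss in sample size.

Algorithm 1 also matches the one-dimensional guarantee of [DLSV23], by the robustness argument of [LMSV25]. Let $p'$ be within total variation distance $k/n$ of $p$. By coupling and a Chernoff bound, except with probability $\delta$, a sample from $p$ is a sample from $p'$ with at most $10k$ replacements. So with probability at least $1-2\delta$,
$$|\hat\mu-\mu_p|\le|\mu_p-\mu_{p'}|+C\epsilon_{n,\delta}(p').$$
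For $d=1$, take $p'$ to be the trimmed distribution of [DLSV23] and bound $\epsilon_{n,\delta}(p')$ by (1). This gives their error function up to a constant.

### 4.2 Density-ratio neighborhoods are too small

**Proof of Proposition 6.** Put $\eta=\sqrt d/n$ and $h_0=1/(4d^{1/4})$. For $\theta\in\{\pm1\}^d$, let $p_\theta$ output $0$ with probability $1-\eta$. Otherwise it outputs a vector $\zeta$ of independent signs with mean $h_0\theta$.

Apply Lemma 15 with $h$ equal to $h_0$ times a Bernoulli$(\eta)$ variable, so that $\mathbb Eh^2=1/(16n)$. The mean of $p_\theta$ is $b\theta/\sqrt d$ with $b=d^{3/4}/(4n)$. This gives the lower bound.

Now suppose that $\theta$ is known and $\mathrm dq/\mathrm dp_\theta\le2$. Then $\eta'=q(X\ne0)\le2\eta$, and
$$|\mu_q-\eta'h_0\theta|\le2\eta\sup_{|v|=1}\mathbb E|\langle\zeta-h_0\theta,v\rangle|\le2\eta .$$
Output $h_0\theta$ times the fraction of nonzero samples. By Chebyshev's inequality, this fraction is within $\sqrt{20\eta/n}$ of $\eta'$ with probability at least $\frac9{10}$. The error is then at most $2\eta+h_0\sqrt{20\eta d/n}\le4\sqrt d/n$. ∎

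### 4.3 Minimax optimality over moment classes

**Proof of Corollary 4.** The upper bound is Theorem 2. For the lower bound, take $p\in\mathcal C$ and the family of Theorem 3 with $\gamma=1$. By property 2, every $f\in\mathcal F$ satisfies
$$\mathbb Ef\big(\tfrac12(Y-\mu_q)\big)\le\sup_U\mathbb Ef(UZ)\le1 .$$
So the law of $Y/2$ belongs to $\mathcal C$ for every member of the family. The minimax error over $\mathcal C$ is therefore at least $\epsilon_{n,\delta}(p)/400$. ∎

## References

[ACHLZ26] I. Aden-Ali, Y. Cherapanamjeri, M. M. Høgsgaard, K. G. Larsen, N. Zhivotovskiy. Phase transitions in heavy-tailed mean estimation under $\ell_p$ norms. arXiv:2611.20176.

[Bou02] O. Bousquet. A Bennett concentration inequality and its application to suprema of empirical processes. *C. R. Math.*, 2002.

[BSS12] J. Batson, D. Spielman, N. Srivastava. Twice-Ramanujan sparsifiers. *SIAM J. Comput.*, 2012.

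[CDG19] Y. Cheng, I. Diakonikolas, R. Ge. High-dimensional robust mean estimation in nearly-linear time. SODA 2019.

[CFB19] Y. Cherapanamjeri, N. Flammarion, P. Bartlett. Fast mean estimation with sub-Gaussian rates. COLT 2019.

[CMP16] M. B. Cohen, C. Musco, J. Pachocki. Online row sampling. APPROX 2016.

[CTBJ22] Y. Cherapanamjeri, N. Tripuraneni, P. Bartlett, M. Jordan. Optimal mean estimation without a variance. COLT 2022.

[CV25] S. Compton, G. Valiant. Attainability of two-point testing rates for finite-sample location estimation. arXiv:2502.05730.

[DKKLMS16] I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra, A. Stewart. Robust estimators in high dimensions without the computational intractability. FOCS 2016.

[DKP20] I. Diakonikolas, D. Kane, A. Pensia. Outlier robust mean estimation with subgaussian rates via stability. NeurIPS 2020.

[DLSV23] T. Dang, J. C. H. Lee, M. Song, P. Valiant. Optimality in mean estimation: beyond worst-case, beyond sub-Gaussian, and beyond $1+\alpha$ moments. NeurIPS 2023.

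[Hop20] S. B. Hopkins. Mean estimation with sub-Gaussian rates in polynomial time. *Ann. Statist.*, 2020.

[LM19a] G. Lugosi, S. Mendelson. Sub-Gaussian estimators of the mean of a random vector. *Ann. Statist.*, 2019.

[LM19b] G. Lugosi, S. Mendelson. Near-optimal mean estimators with respect to general norms. *Probab. Theory Relat. Fields*, 2019.

[LM21] G. Lugosi, S. Mendelson. Robust multivariate mean estimation: the optimality of trimmed mean. *Ann. Statist.*, 2021.

[LMSV25] J. C. H. Lee, W. McKelvie, M. Song, P. Valiant. All-purpose mean estimation over $\mathbb R$. ICML 2025.

[LT91] M. Ledoux, M. Talagrand. *Probability in Banach Spaces*. Springer, 1991.

[ORT26] R. I. Oliveira, Z. F. Rico, P. Thompson. The optimization landscape of robust high-dimensional mean estimation: stability, moment adaptation, and mirror descent reweighting. arXiv:2611.14966.

[Pis12] G. Pisier. Grothendieck's theorem, past and present. *Bull. Amer. Math. Soc.*, 2012.

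[SCV18] J. Steinhardt, M. Charikar, G. Valiant. Resilience: a criterion for learning in the presence of arbitrary outliers. ITCS 2018.

[SV13] N. Srivastava, R. Vershynin. Covariance estimation for distributions with $2+\varepsilon$ moments. *Ann. Probab.*, 2013.

[Tal95] M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. IHÉS*, 1995.

[Tsy09] A. Tsybakov. *Introduction to Nonparametric Estimation*. Springer, 2009.

[vPZ26] B. van Parys, B. Zwart. Optimal estimators for heavy-tailed mean estimation via convex analysis. arXiv:2606.27899.

[WCMR24] J. Whitehouse, B. Chugg, D. Martinez-Taboada, A. Ramdas. Nonasymptotic heavy-tailed mean estimation in smooth Banach spaces. arXiv:2411.11271.

[WG26] Q. Wang, C. Gao. Instance-optimal adaptive location estimation via multiscale mid-summaries. arXiv:2609.20749.

## Appendix A: Evaluating the Error Function

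Throughout this appendix, $a=|\langle Z,u\rangle|$ for a unit vector $u$.

**Proof of Proposition 5.** We have already noted that $\epsilon=\epsilon_{n,\delta}(p)$ is at most (1). Put $\Lambda=n\epsilon$.

We claim that $\Lambda/k\to\infty$. Otherwise $\Lambda/k\le t$ along a subsequence, for some fixed $t$, and then $\epsilon\to0$ along it. But $\epsilon\ge\sup_u\mathbb E\min(a,a^2/t)>0$, a contradiction.

By Fubini's theorem, for almost every $u$ we have $a>0$ almost surely on $\{Z\ne0\}$. Fix such a $u$. By (3) and dominated convergence,
$$n\epsilon^2\ge\mathbb E\big[(R^2+ka^2)\,\mathbf 1[\Lambda a\ge2kR^2]\big]\ge(1-o(1))\,(\operatorname{tr}\Sigma+k\,u^\top\Sigma u).$$
Now let $u$ approach a top eigenvector of $\Sigma$. ∎

**The opening example.** Take $\epsilon=Cn^{-5/6}$ in Definition 1, and note that $|\mu_p|=2n^{-2/3}$. On the sphere, the first argument of the minimum contributes $O(n^{-1/3}\cdot n^{-1/2})$. At $2e_1$ and at $0$, the second argument contributes $O(n^{-2/3}/(n\epsilon))$. Hence $\epsilon_{n,\delta}(p)=O(n^{-5/6})$, while $\operatorname{tr}\Sigma=\Theta(n^{-1/3})$.

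**Marginal moments of order $r\in(1,2)$.** Suppose that $\mathbb Ea^r\le1$ for all $u$. Averaging over a Gaussian direction gives $\mathbb ER^r\le2d^{r/2}$. The inequality $\min(x,y)\le x^{2-r}y^{r-1}$ and Hölder's inequality then give
$$H_p(\epsilon)\le C\sqrt{\frac dn}+C\Big(\frac{d+k}{n\epsilon}\Big)^{r-1}.$$
So $\epsilon_{n,\delta}(p)=O\big(\sqrt{d/n}+((d+k)/n)^{1-1/r}\big)$, which is the rate of [CTBJ22].

**The rate (2).** Suppose that $\|\Sigma\|\le\sigma^2$ and $\mathbb ER\le m$. The inequality $\min(x,y)\le x^{2/3}y^{1/3}$ and Hölder's inequality give
$$H_p(\epsilon)\le\frac m{\sqrt n}+\frac{(\sigma m)^{2/3}}{(n\epsilon)^{1/3}}+\frac{k\sigma^2}{n\epsilon}.$$
As $m\le\sigma\sqrt n$, it follows that $\epsilon_{n,\delta}(p)$ is at most a constant times (2).

For the converse, the uniform distribution on $\pm\sigma e_1$ lies in the class and has $\epsilon_{n,\delta}\ge\sigma\sqrt{k/n}$. Next, put $\eta=m/(\sigma\sqrt n)$. Let $Z=0$ with probability $1-\eta$, and otherwise let
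$$Z=\pm\frac{\sigma}{2\sqrt\eta}\,e_1+\frac m{2\eta}\,S,$$
with a uniform sign and an independent uniform unit vector $S\in e_1^\perp$. This distribution lies in the class because $d\ge n$ and $\sigma\le m\le\sigma\sqrt n$. Taking $u=e_1$ gives
$$H_p(\epsilon)\ge\min\Big(\frac{\sigma\sqrt\eta}2,\ \frac{\sigma^2\eta}{4\epsilon}\Big).$$
Hence $\epsilon_{n,\delta}(p)\ge\sigma\sqrt\eta/2=\sqrt{\sigma m}/(2n^{1/4})$. Corollary 4 now yields (2).
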